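# Linearly Lindelöf Dowker spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is an old problem whether every normal linearly Lindelöf space is Lindelöf. We give two constructions of counterexamples. One uses a good scale, and the other uses a P-point or $\mathfrak d=\aleph_1$. In particular, there is a counterexample in $L$, under Martin's Axiom, and whenever $2^{\aleph_0}\le\aleph_2$.

## 1. Introduction

All spaces are Hausdorff. A space is *linearly Lindelöf* if every open cover linearly ordered by inclusion has a countable subcover. Equivalently, every subset of regular uncountable cardinality has a complete accumulation point.

**Problem.** Is every normal linearly Lindelöf space Lindelöf?

The problem goes back to Miščenko [14] and Howes [6]; see Rudin [18]. Countably paracompact linearly Lindelöf spaces are Lindelöf, so a counterexample must be a Dowker space.

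**Previous results.** Miščenko [14] constructed a Tychonoff linearly Lindelöf space that is not Lindelöf, and Buzyakova and Gruenhage found another (see [2]). Kunen [12, 13] constructed locally compact examples. Kojman and Lubitch [10] obtained sequentially linearly Lindelöf examples from good scales, and Pavlov [15] obtained a consistent first countable example. In the positive direction, monotonically normal linearly Lindelöf spaces are Lindelöf; see [8] for a stronger result. To my knowledge, no normal example was known in any model of set theory.

**Main Theorem.** *Each of the following implies that there is a zero-dimensional, normal, linearly Lindelöf space that is not Lindelöf.*

1. *Some singular cardinal of countable cofinality carries a good scale.*
2. *There is a P-point ultrafilter on $\omega$.*
3. *$\mathfrak d=\aleph_1$.*

P-points exist if $\mathfrak d=\mathfrak c$ [9]. The principle $\square_\mu$ gives a good scale at $\mu$ [4], and its failure at a singular strong limit implies $\mathsf{AD}^{L(\mathbb R)}$ [20]. Hence:

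**Corollary.** *There is such a space if $\mathfrak d=\mathfrak c$, and there is one if $\mathfrak c\le\aleph_2$. If there is none, then $\aleph_1<\mathfrak d<\mathfrak c$, there are no P-points, and the Axiom of Determinacy holds in $L(\mathbb R)$.*

Thus a positive answer to the Problem cannot be proved in ZFC, if ZFC is consistent. It is refuted by each of CH, MA, PFA and Martin's Maximum. The last of these rules out hypothesis (1) by [5], so the second construction covers cases the first does not. I do not obtain an example in ZFC alone.

**The method.** Rinot and Shalev [16] obtain Dowker spaces by arranging that any two large sets are guessed at a single point. Two disjoint closed sets then cannot both be large, and normality reduces to a separation problem for small sets. Their guessing comes from the fact that a large subset of a Souslin tree is somewhere dense.

We follow them in aiming to make any two large closed sets meet; we do not use their principle $\clubsuit_{\mathrm{AD}}$ itself. Lemmas 3.4 and 5.6 are the statements of this kind, and Lemma 3.2 resembles somewhere density. To separate the remaining closed sets we pass to a larger space, as Rudin did in [17].

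The spaces of [16], like the Kojman–Shelah space [11], have open initial segments and so are not linearly Lindelöf. The new work is to remove that obstruction while keeping normality.

## 2. Preliminaries

A *$\sigma$-filter* is a proper filter closed under countable intersections. An *extension* of one always means a larger $\sigma$-filter. A property holds *almost everywhere* (a.e.) if it holds on a member of the filter. A set is *positive* if it meets every member. A family of sets can be adjoined to a $\sigma$-filter exactly when all its countable intersections are positive.

**Lemma 2.1.**

(a) *If every $\sigma$-filter on a space $Y$ is contained in a convergent proper filter, then $Y$ is Lindelöf.*

(b) *Let $X$ be a subspace of a regular Lindelöf space $Y$. Suppose that any two closed subsets of $X$ with a common closure point in $Y\setminus X$ intersect. Then $X$ is normal.*

*Proof.* (a) If an open cover has no countable subcover, the complements of its members generate a $\sigma$-filter contained in no convergent proper filter.

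(b) Disjoint closed subsets of $X$ have disjoint closures in the normal space $Y$. ∎

For ordinal functions on $\omega$, the relations $<$ and $\le$ are pointwise. A star means that finitely many exceptions are allowed.

A function $h$ is an *exact upper bound* (eub) of a $<^*$-increasing sequence $\langle f_\alpha:\alpha<\delta\rangle$ if every $f_\alpha<^*h$, and every $g<^*h$ satisfies $g<^*f_\alpha$ for some $\alpha<\delta$. An eub is a least upper bound, so it is unique modulo finite.

Let $\langle\kappa_n:n<\omega\rangle$ be increasing regular cardinals with supremum $\mu$. A *scale* is a $<^*$-increasing cofinal sequence $\langle g_\alpha:\alpha<\mu^+\rangle$ in $\prod_n\kappa_n$. It is *good* if, for every $\delta<\mu^+$ of uncountable cofinality, there are a cofinal $E\subseteq\delta$ and $m<\omega$ such that $\langle g_\alpha(n):\alpha\in E\rangle$ is strictly increasing for all $n\ge m$. Requiring this only on a club gives an equivalent existence statement.

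We use two results of Shelah [19].

**Fact 2.2** ([7, Lemma 24.10]). *A $<^*$-increasing sequence whose length has cofinality greater than $\mathfrak c$ has an eub.*

**Fact 2.3.** *If $\mu=\mathfrak c^{+\omega}$ and $\mu^{\aleph_0}>\mu^+$, then $\mu$ carries a good scale.*

For Fact 2.3, the set $\operatorname{pcf}\{\mathfrak c^{+(n+1)}:n<\omega\}$ is an interval of regular cardinals with maximum $\mu^{\aleph_0}$ (see [1]). It therefore contains $\mu^{++}$. This yields a good scale by [19, Chapter II, §1]; see also the exposition in [3, §4].

## 3. A space from a good scale

**Theorem A.** *If a singular cardinal $\mu$ of countable cofinality carries a good scale, there is a zero-dimensional, normal, linearly Lindelöf, non-Lindelöf space of cardinality $\mu^+$.*

Put $\lambda=\mu^+$ and fix a good scale $\langle g_\alpha:\alpha<\lambda\rangle$ in $\prod_n\kappa_n$. We may assume $\kappa_0>\omega_1$. Let
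$$L_n=\{\xi:0<\xi\le\kappa_n,\ \operatorname{cf}\xi\ne\omega\}.$$
Countably many ordinals below a point of $L_n$ have supremum below that point.

Define $f_\alpha\in\prod_nL_n$ for $\alpha\le\lambda$ as follows.

- If $\alpha<\lambda$ has uncountable cofinality, take $E,m$ witnessing goodness, with $|E|<\kappa_m$. Put $f_\alpha(n)=\sup_{\beta\in E}g_\beta(n)$ for $n\ge m$, and $f_\alpha(n)=1$ for $n<m$.
- For all other $\alpha<\lambda$, put $f_\alpha(n)=g_\alpha(n)+1$.
- Put $f_\lambda(n)=\kappa_n$.

In the first case $f_\alpha$ is an eub of $\langle g_\beta:\beta<\alpha\rangle$. Hence $f_\alpha\le^*g_{\alpha+1}<^*f_\beta$ whenever $\alpha<\beta\le\lambda$. So $\vec f$ is $<^*$-increasing, and
$$f_\delta\text{ is an eub of }\vec f\restriction\delta\quad\text{whenever }\delta\le\lambda\text{ and }\operatorname{cf}\delta>\omega.\tag{1}$$

Let $Y$ be the set of $x\in\prod_nL_n$ such that $x=^*f_\alpha$ for some $\alpha\le\lambda$, and write $\rho(x)$ for this $\alpha$. Put
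$$X=\{x\in Y:\rho(x)<\lambda\}.$$
Each fibre of $\rho$ has size $\mu$, so $|X|=\lambda$.

Give $Y$ the topology generated by the sets
$$\{y:y>g\}\quad\Big(g\in\prod_n\kappa_n\Big),\qquad\{y:y(n)\le\xi\}\quad(n<\omega,\ \xi\le\kappa_n).$$
This topology refines the product of the order topologies, in which all the displayed sets are closed. So $Y$ is Hausdorff and zero-dimensional. A neighbourhood base at $x$ consists of the sets
$$U(x,g,m)=\{y\in Y:y>g\text{ and }y(n)\le x(n)\text{ for all }n<m\},\qquad g<x,\ m<\omega.$$
Each contains the *box* $(g,x]=\{y\in Y:g<y\le x\}$. If $\rho(x)=\lambda$, the boxes themselves form a neighbourhood base at $x$.

The underlying set is essentially that of Kojman and Shelah [11], who use the box topology. Here a neighbourhood imposes lower bounds on all coordinates but upper bounds on only finitely many. Declaring cones in a scale to be open is an idea of Todorčević [21].

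**Lemma 3.1.** *For every $\alpha\le\lambda$, the subspace $Y_\alpha=\{x:\rho(x)\le\alpha\}$ is Lindelöf.*

*Proof.* Take a $\sigma$-filter on $Y_\alpha$. Let $\delta$ be least such that $\{\rho\le\delta\}$ is positive, and adjoin this set. For each $\beta<\delta$ we have $\rho>\beta$ a.e. We first find $m$ and an extension in which
$$\text{for every }g<f_\delta,\text{ a.e. }x\text{ satisfies }g(n)<x(n)\le f_\delta(n)\text{ for all }n\ge m.\tag{2}$$

If $\{\rho=\delta\}$ is positive, then for some $m$ the set of points agreeing with $f_\delta$ from $m$ onward is positive. Adjoin it.

Otherwise $\operatorname{cf}\delta>\omega$, by countable completeness. Adjoin a positive set of the form $\{x:\forall n\ge m_0\ x(n)\le f_\delta(n)\}$. For $g<f_\delta$ put
$$S(g,m)=\{x:\forall n\ge m\ x(n)>g(n)\}.$$
Suppose that for every $m\ge m_0$ there is $h_m<f_\delta$ with $S(h_m,m)$ not positive. Then $h=\sup_mh_m<f_\delta$, so $h<^*f_\beta$ for some $\beta<\delta$ by (1). Almost every $x$ then lies in $\bigcup_mS(h_m,m)$, a contradiction. Thus for some $m\ge m_0$ all the sets $S(g,m)$ are positive. Any countable intersection of them contains another, so we may adjoin them all. This gives (2).

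Now, successively for $n<m$, let $y(n)$ be the least $\xi$ such that $\{x:x(n)\le\xi\}$ is positive, and adjoin that set. Countable completeness gives $y(n)\in L_n$. Put $y(n)=f_\delta(n)$ for $n\ge m$. Then $y\in Y_\alpha$, and every box $(g,y]$ contains almost every point. Apply Lemma 2.1(a). ∎

**Lemma 3.2.** *Let $A\subseteq X$ have size $\lambda$, and let $m<\omega$. There are $k\ge m$ and $s\in\prod_{n<k}L_n$ such that, for every $g\in\prod_n\kappa_n$, the set*
$$A(s,g)=\{a\in A:s\subseteq a\text{ and }a(n)>g(n)\text{ for all }n\ge k\}$$
*has size $\lambda$.*

*Proof.* Otherwise, for each $s$ of length at least $m$, choose $h_s$ with $|A(s,h_s)|\le\mu$. There are fewer than $\kappa_n$ sequences $s$ of length at most $n$. Hence
$$h(n)=\sup\{h_s(n):m\le|s|\le n\}<\kappa_n.$$
All but at most $\mu$ points of $A$ are $>^*h$ and lie in none of the sets $A(s,h_s)$. Take such a point $a$, and $k\ge m$ with $a(n)>h(n)$ for all $n\ge k$. Then $a\in A(s,h_s)$ for $s=a\restriction k$, a contradiction. ∎

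**Lemma 3.3.** *$X$ is linearly Lindelöf but not Lindelöf.*

*Proof.* A set of regular uncountable size less than $\lambda$ lies in some $Y_\alpha$ with $\alpha<\lambda$. It has a complete accumulation point there by Lemma 3.1.

Suppose $A\subseteq X$ has size $\lambda$ and no complete accumulation point. For each $a\in A$ choose $U(a,h_a,m_a)$ meeting $A$ in at most $\mu$ points, with $m_a$ so large that $a(n)<\kappa_n$ for $n\ge m_a$. Shrinking $A$, assume that all $m_a$ equal $m$. Take $k,s$ from Lemma 3.2, and take $a\in A$ extending $s$. Then $\lambda$ many points of $A$ agree with $a$ below $k$ and exceed it from $k$ onward. They all lie in $U(a,h_a,m)$, a contradiction.

Finally, the open sets $\{x:x(n)\le\xi\}$ with $\xi<\kappa_n$ cover $X$. Given countably many of them, choose $h\in\prod_n\kappa_n$ bounding the ordinals $\xi$ used at each coordinate. A finite modification of some $f_\alpha$, $\alpha<\lambda$, is a point of $X$ everywhere above $h$. It is not covered. ∎

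**Lemma 3.4.** *If closed subsets $A,B$ of $X$ have a common closure point $t\in Y\setminus X$, then $A\cap B\ne\emptyset$.*

*Proof.* Put $A_m=\{x\in A:\forall n\ge m\ x(n)<\kappa_n\}$, and define $B_m$ likewise. These sets increase to $A$ and $B$. Countable intersections of neighbourhoods of $t$ are neighbourhoods of $t$. So we may fix $m$ such that $t\in\overline{A_m}\cap\overline{B_m}$ and $t(n)=\kappa_n$ for $n\ge m$.

For $s<t\restriction m$ and $h\in\prod_{n\ge m}\kappa_n$, choose
$$a_{s,h}\in A_m\cap(s\cup h,t],\qquad b_{s,h}\in B_m\cap(s\cup h,t].$$
There are fewer than $\kappa_m$ choices of $s$. We can therefore construct a pointwise strictly increasing sequence $\langle h_j:j<\omega_1\rangle$ in $\prod_{n\ge m}\kappa_n$ such that:

- $h_j=^*f_{\alpha_j}$, with the ordinals $\alpha_j<\lambda$ strictly increasing;
- $h_{j+1}$ exceeds every $a_{s,h_j}$ and $b_{s,h_j}$ on $[m,\omega)$.

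Let $\delta=\sup_j\alpha_j$ and $z=(t\restriction m)\cup\sup_jh_j$. Then $z\in\prod_nL_n$, and $z$ is an eub of $\vec f\restriction\delta$. By (1), $z=^*f_\delta$, so $z\in X$.

Given $g<z$, put $s=g\restriction m$ and choose $j$ with $g<h_j$ on $[m,\omega)$. Both $a_{s,h_j}$ and $b_{s,h_j}$ lie in $(g,z]$. Thus every neighbourhood of $z$ meets $A$ and $B$, so $z\in A\cap B$. ∎

Lemmas 2.1(b), 3.1 and 3.4 show that $X$ is normal. This proves Theorem A.

## 4. A game on filters

Let $\mathcal F$ be a proper filter on $\omega$ containing the cofinite sets. Consider the following variant of the Galvin–McKenzie P-point game. In round $j<\omega$:

- Player I plays a finite family of subsets of $\omega$ whose union belongs to $\mathcal F$.
- Player II plays a finite subset $u_j$ of one member of that family.

Player II wins if $\bigcup_ju_j\in\mathcal F$. Call $\mathcal F$ *suitable* if I has no winning strategy.

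**Lemma 4.1.** *Every P-point is suitable. If $\mathfrak d=\aleph_1$, there is a suitable filter.*

*Proof.* For a strategy $\sigma$ of I, a *position* is a finite sequence of legal moves of II against $\sigma$. There are countably many positions.

Let $\mathcal F$ be a P-point and $\sigma$ a strategy. For each position $p$ choose $a_p\in\sigma(p)\cap\mathcal F$. Choose $b\in\mathcal F$ and integers $m_p$ with $b\setminus m_p\subseteq a_p$. We run two plays at once. Start with $p_0=p_1=\emptyset$ and $k_0=m_\emptyset$. Recursively choose $k_{j+1}>\max(k_j,m_{p_{j+1}})$, and let $p_{j+2}$ extend $p_j$ by the move $b\cap[k_j,k_{j+1})$. This move is legal because $k_j\ge m_{p_j}$. The even and odd positions give two plays whose outcomes have union $b\setminus k_0$. One of the outcomes lies in $\mathcal F$.

Now assume $\mathfrak d=\aleph_1$, and fix a $<^*$-increasing dominating sequence $\langle d_\alpha:\alpha<\omega_1\rangle$ in $\omega^\omega$. Choose infinite sets $b_\alpha\subseteq\omega$, decreasing modulo finite, such that $d_\alpha(n)<n'$ whenever $n<n'$ belong to $b_\alpha$. Let $\mathcal F$ be generated by these sets and the cofinite sets.

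Given $\sigma$, there are $\beta<\omega_1$ and integers $m_p$ with $b_\beta\setminus m_p\subseteq\bigcup\sigma(p)$ for all positions $p$. Let $d(n)$ bound $m_p$ for the finitely many positions $\langle\{n_0\},\dots,\{n_j\}\rangle$ with $n_0<\dots<n_j\le n$. Take $\alpha\ge\beta$ with $d<^*d_\alpha$. Then II may legally play the elements of a sufficiently late tail of $b_\alpha$ one at a time, and wins. ∎

## 5. A space from a suitable filter

**Theorem B.** *Suppose that there is a suitable filter and that $\mu^{\aleph_0}=\mu^+$ for $\mu=\mathfrak c^{+\omega}$. Then there is a zero-dimensional, normal, locally Lindelöf, linearly Lindelöf space that is not Lindelöf.*

### 5.1. The space

Fix a suitable filter $\mathcal F$. Put $\kappa_n=\mathfrak c^{+(n+1)}$ and $\lambda=\mu^+$, so that $\kappa_n^{\aleph_0}=\kappa_n$ and $\lambda^{\aleph_0}=\lambda$. The product $\prod_n\kappa_n$ has size $\lambda$, and any $\mu$ of its members have a $<^*$-bound. So it carries a scale $\vec f=\langle f_\alpha:\alpha<\lambda\rangle$, which need not be good. Put $f_\lambda(n)=\kappa_n$.

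A *ladder in* a set $x$ is a function $c\in\prod_n(x\cap\kappa_n)$. For an ultrafilter $\mathcal U\supseteq\mathcal F$ put
$$\|c\|_{\mathcal U}=\min\{\alpha<\lambda:c\le_{\mathcal U}f_\alpha\},$$
and let
$$\Sigma(x)=\{\|c\|_{\mathcal U}:c\text{ is a ladder in }x,\ \mathcal U\supseteq\mathcal F\text{ is an ultrafilter}\}.$$
For $\alpha<\beta\le\lambda$ we have
$$\|c\|_{\mathcal U}\in(\alpha,\beta]\iff f_\alpha<_{\mathcal U}c\le_{\mathcal U}f_\beta.\tag{3}$$

Let $\mathrm{Sk}$ denote the Skolem hull in $\mathfrak H=(H(\lambda^{++}),\in,\lhd,\vec f)$, where $\lhd$ is a well-order. Using $\lhd$-least bijections, we code $\omega$-sequences from $\kappa_n$ by elements of $\kappa_n$, and $\omega$-sequences from $\lambda$ by elements of $\lambda$.

Let $Y$ consist of the sets $x\subseteq\lambda$ satisfying:

- **(Y1)** $\mathfrak c\subseteq x=\mathrm{Sk}(x)\cap\lambda$.
- **(Y2)** For every $n$, every $\omega$-sequence from $x\cap\kappa_n$ belongs to $\mathrm{Sk}(x)$.
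- **(Y3)** $\operatorname{cf}(\sup x)>\omega$.
- **(Y4)** $\Sigma(x)\setminus x$ is a finite set of ordinals of cofinality $\omega$.

Give $Y$ the topology inherited from the Cantor cube $2^\lambda$. The full set $\lambda$ is a point of $Y$. Our space is
$$X=Y\setminus\{\lambda\}.$$

The sets satisfying (Y1) form a closed subset of $2^\lambda$. Let $e_\zeta:\zeta\to|\zeta|$ be the $\lhd$-least bijection. If $x$ satisfies (Y1) and $\xi<\zeta\in x$, then
$$\xi\in x\iff e_\zeta(\xi)\in x.\tag{4}$$

**Lemma 5.1.** *Suppose $x$ satisfies (Y1)–(Y3). Then $x$ is closed under countable suprema, and $\Sigma(x)\cap\sup x\subseteq x$.*

*Proof.* Let $\alpha<\sup x$ with $\alpha\notin x$, and put $\alpha^*=\min(x\setminus\alpha)$. Then $x\cap\alpha^*\subseteq\alpha$. By (Y1), $\alpha^*$ is a limit ordinal of cofinality greater than $\mathfrak c$, say $\kappa_m$.

Suppose $\alpha=\sup_k\xi_k$ with $\xi_k\in x$. Take an increasing cofinal map $\pi:\kappa_m\to\alpha^*$ in $\mathrm{Sk}(x)$, and let $j_k\in x$ be least with $\pi(j_k)\ge\xi_k$. By (Y2), $\pi(\sup_kj_k)\in x\cap[\alpha,\alpha^*)$, a contradiction. Together with (Y3), this proves the first assertion.

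Suppose instead that $\alpha=\|c\|_{\mathcal U}$ for a ladder $c$ in $x$. By Fact 2.2, $\vec f\restriction\alpha^*$ has an eub $h\in\mathrm{Sk}(x)$. We may assume $0<h(n)<\kappa_n$ for all $n$.

We claim that $\operatorname{cf}h(n)\le\kappa_m$ for almost all $n$. Fix a cofinal $E\subseteq\alpha^*$ of size $\kappa_m$. Whenever $\operatorname{cf}h(n)>\kappa_m$, put
$$g(n)=\sup\{f_\beta(n):\beta\in E,\ f_\beta(n)<h(n)\},$$
and put $g(n)=0$ otherwise. Then $g<h$. If the first case occurred infinitely often, no $f_\beta$ with $\beta\in E$ would be $>^*g$, contrary to exactness.

So there are $l<\omega$ and a sequence $\langle\pi_n:n<\omega\rangle\in\mathrm{Sk}(x)$ of maps $\pi_n:\kappa_l\to h(n)$ with cofinal ranges. We have $c<_{\mathcal U}h$. When $c(n)<h(n)$, let $j_n$ be least with $\pi_n(j_n)\ge c(n)$; otherwise let $j_n=0$. Each $j_n$ is in $x\cap\kappa_l$, so (Y2) puts $c'=\langle\pi_n(j_n):n<\omega\rangle$ in $\mathrm{Sk}(x)$. Since $c'<h$, there is $\beta\in x\cap\alpha^*$ with $c'<^*f_\beta$. Then $\alpha\le\beta$, again a contradiction. ∎

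Below, an *elementary submodel* is one of a sufficiently large $H(\chi)$, with $\mathfrak H$ and $\mathcal F$ as elements.

**Lemma 5.2.**

(a) *If $M$ is an elementary submodel closed under $\omega$-sequences, with $\mathfrak c\subseteq M$ and $|M|<\mu$, then $M\cap\lambda\in X$.*

(b) *If $x\in Y$ and $\kappa_n\not\subseteq x$, then $x\cap\kappa_n$ is bounded in $\kappa_n$.*

(c) *If $x\in X$, then $\kappa_n\not\subseteq x$ for all large $n$, and $x$ is bounded in $\lambda$.*

*Proof.* (a) Conditions (Y1)–(Y3) follow from elementarity, closure and coding. A ladder in $M$ belongs to $M$, so it is $<^*f_\beta$ for some $\beta\in M\cap\lambda$. Lemma 5.1 now gives $\Sigma(M\cap\lambda)\subseteq M$.

(b) We show by induction on $n$ that $|x\cap\kappa_n|=\kappa_n$ implies $\kappa_n\subseteq x$. Write $\kappa_n=\theta^+$, and choose $\zeta\in x\cap\kappa_n$ with $|x\cap\zeta|=\theta$. By (4), $|x\cap\theta|=\theta$. Hence $\theta\subseteq x$, by induction or by (Y1). By (4) again, every $\zeta\in x\cap\kappa_n$ is a subset of $x$, so $\kappa_n\subseteq x$.

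(c) If $\mu\subseteq x$, every $f_\alpha$ with $\alpha<\lambda$ is a ladder in $x$, so $\Sigma(x)=\lambda$. By (Y4), $x$ contains every successor ordinal below $\lambda$, and so $x=\lambda$. This proves the first assertion. For $\alpha\in x$ we have $f_\alpha(n)\in x\cap\kappa_n$ for all $n$. By (b), these functions have a common $<^*$-bound in $\prod_n\kappa_n$, so $x$ is bounded. ∎

### 5.2. The space $Y$ is Lindelöf

A $\sigma$-filter on $Y$ *omits* $W\subseteq\lambda$ if, for each $\xi\in W$, we have $\xi\notin x$ a.e. It *decides* $W$ if, for each $\xi\in W$, either $\xi\in x$ a.e. or $\xi\notin x$ a.e. Note that
$$\text{no extension omits }W\iff\text{some countable }d\subseteq W\text{ is met by a.e. }x.\tag{5}$$

**Lemma 5.3.** *Let $\mathcal G$ be a $\sigma$-filter on $Y$.*

(a) *Let $\nu$ be $\lambda$ or one of the $\kappa_n$. There are $\gamma\le\nu$ of uncountable cofinality and an extension of $\mathcal G$ omitting $[\gamma,\nu)$ in which cofinally many $\xi<\gamma$ satisfy $\xi\in x$ a.e.*

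(b) *For every $n$, some extension of $\mathcal G$ decides $\kappa_n$.*

*Proof.* (a) Let $\gamma$ be least such that some extension omits $[\gamma,\nu)$, and pass to that extension. Clearly $\gamma>0$. By minimality and (5), for each $\beta<\gamma$ some countable $d_\beta\subseteq[\beta,\gamma)$ is met by a.e. $x$.

If $\gamma$ were a successor or had cofinality $\omega$, then $\gamma<\nu$ and $\gamma\in x$ a.e., by (Y1) or Lemma 5.1. This is impossible, so $\operatorname{cf}\gamma>\omega$. Given $\beta_0<\gamma$, recursively choose $\beta_{k+1}<\gamma$ above $d_{\beta_k}$. Then $\sup_k\beta_k<\gamma$, and this ordinal belongs to a.e. $x$.

(b) Every $\sigma$-filter decides $\mathfrak c$. If a $\sigma$-filter decides the cardinal preceding $\kappa_n$, then the extension given by (a) for $\nu=\kappa_n$ decides $\kappa_n$, by (4). ∎

**Proposition 5.4.** *$Y$ is Lindelöf.*

*Proof.* Let $\mathcal G$ be a $\sigma$-filter on $Y$. We construct an increasing sequence of extensions whose union converges to a point $y\in2^\lambda$. The main task is to ensure (Y4) for $y$.

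**Step 1: a finite sequence of intervals.** Apply Lemma 5.3(a) with $\nu=\lambda$, obtaining $\gamma$, and replace $\mathcal G$ by the extension. By (Y4),
$$\text{if }\gamma\le\alpha<\lambda\text{ and }\operatorname{cf}\alpha\ne\omega,\text{ then }\alpha\notin\Sigma(x)\text{ a.e.}\tag{6}$$

We extend $\mathcal G$ further to obtain limit ordinals $\lambda=\delta_0>\dots>\delta_r=\gamma$, possibly with $r=0$, such that
$$\text{for all }i<r\text{ and }\eta<\delta_i,\quad\Sigma(x)\cap(\delta_{i+1},\eta]=\emptyset\text{ a.e.}\tag{7}$$

Suppose the limit ordinal $\delta_i>\gamma$ has been defined. For $\beta\in[\gamma,\delta_i)$, let $\mathcal S_\beta$ be the family of sets
$$\{x:\Sigma(x)\cap(\beta,\eta]=\emptyset\},\qquad\beta<\eta<\delta_i.$$
We claim that some $\mathcal S_\beta$ can be adjoined to $\mathcal G$. Otherwise, for each $\beta$ there are countably many $\eta<\delta_i$ such that a.e. $\Sigma(x)$ meets one of the intervals $(\beta,\eta]$.

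There is then $\varepsilon\in(\gamma,\delta_i]$ of cofinality $\omega$ such that $\Sigma(x)\cap\varepsilon$ is cofinal in $\varepsilon$ a.e. Indeed, if $\operatorname{cf}\delta_i=\omega$, take $\varepsilon=\delta_i$. If not, a single $\eta$ works for each $\beta$, and we iterate $\beta\mapsto\eta$ countably many times. By (Y4) and Lemma 5.1, $\varepsilon\in x$ a.e. This contradicts the omission of $[\gamma,\lambda)$.

Let $\delta_{i+1}$ be the least $\beta$ for which $\mathcal S_\beta$ can be adjoined, and adjoin it. By minimality and (6), $\delta_{i+1}$ is not a successor. The decreasing sequence reaches $\gamma$ in finitely many steps.

Now keep $\mathcal G$ fixed, and put
$$K=\{\xi:\xi\in x\text{ for }\mathcal G\text{-a.e. }x\},\qquad I=\{i<r:\operatorname{cf}\delta_i>\omega\}.$$
Thus $K$ is a cofinal subset of $\gamma$.

**Step 2: the sets to be omitted.** For $i<r$ and $n<\omega$ put
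$$Z_{i,n}=\{\xi<\kappa_n:f_{\delta_{i+1}}(n)<\xi\le f_{\delta_i}(n)\}.$$
If $\gamma=\lambda$, let $D_n=\emptyset$. Otherwise let
$$D_n=\{\xi\le f_\gamma(n):K\cap[\xi,f_\gamma(n)]=\emptyset\}.$$
For $\beta\in K$, all values of $f_\beta$ lie in $K$, and $f_\beta<^*f_\gamma$. Since $K$ is cofinal in $\gamma$, it follows that
$$\text{if }c(n)\in D_n\text{ for }\mathcal U\text{-almost all }n,\text{ then }\|c\|_{\mathcal U}=\gamma.\tag{8}$$

For $\vec\eta,\vec\beta\in\lambda^r$ put
$$W_n(\vec\eta,\vec\beta)=D_n\cup\bigcup_{i<r}\{\xi\in Z_{i,n}:\xi\le f_{\eta_i}(n)\text{ or }\xi>f_{\beta_i}(n)\}.$$

Let $\mathcal H$ extend $\mathcal G$, and let $\eta_i<\delta_i$ for $i<r$. Call a pair $(a,\vec\beta)$, with $a\subseteq\omega$, *admissible for* $(\mathcal H,\vec\eta)$ if:

- $\beta_i<\delta_i$ for $i\in I$, and $\beta_i=\delta_i$ for $i\notin I$;
- for every finite $u\subseteq a$, some extension of $\mathcal H$ omits $\bigcup_{n\in u}W_n(\vec\eta,\vec\beta)$.

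**Claim.** *There are finitely many admissible pairs whose first coordinates have union in $\mathcal F$.*

*Proof of the Claim.* By compactness of the space of ultrafilters extending $\mathcal F$, it suffices to find, for each such $\mathcal U$, an admissible pair with $a\in\mathcal U$. Fix $\mathcal U$ and write $\|c\|$ for $\|c\|_{\mathcal U}$.

Take a countable elementary submodel $N$ containing $\mathcal H,\vec\eta,\vec\delta,K$. For $i\in I$ let
$$T_i=\{\|c\|:c\text{ is a ladder in }N\}\cap\delta_i.$$
These ladders need not themselves be elements of $N$. For $i<r$ choose $\eta_i'\in[\eta_i,\delta_i)$, making it an upper bound for $T_i$ whenever $i\in I$ and $T_i$ is bounded in $\delta_i$.

By countable completeness, (6) and (7), there is $x\in\bigcap(\mathcal H\cap N)$ such that $\Sigma(x)$ misses $\gamma$, each $\delta_i$ with $i\in I$, and each interval $(\delta_{i+1},\eta_i']$.

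For $i\in I$ define
$$t_i(n)=\sup(x\cap N\cap Z_{i,n}),\qquad h_i(n)=\min\{\zeta\in N\cap\mathrm{Ord}:\zeta\ge t_i(n)\}.$$
We show that
$$h_i\le_{\mathcal U}f_{\beta_i}\quad\text{for some }\beta_i<\delta_i.\tag{9}$$

This is trivial if $x\cap N\cap Z_{i,n}$ is empty for $\mathcal U$-almost all $n$. Otherwise, choose a ladder $c$ in $x\cap N$ with $c(n)\in Z_{i,n}$ for $\mathcal U$-almost all $n$. By (3) and the choice of $x$, we have $\eta_i'<\|c\|<\delta_i$. As $\|c\|\in T_i$, the set $T_i$ must be unbounded in $\delta_i$.

By Lemma 5.1, $t_i$ is a ladder in $x$. Since $t_i\le f_{\delta_i}$ and $\delta_i\notin\Sigma(x)$, we have $\|t_i\|<\delta_i$. Choose a ladder $c'$ in $N$ with $\|t_i\|<\|c'\|<\delta_i$. Then $t_i<_{\mathcal U}c'$. The values of $c'$ belong to $N$, so $h_i\le_{\mathcal U}c'$. This proves (9), with $\beta_i=\|c'\|$.

Put $\beta_i=\delta_i$ for $i\notin I$, and define
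$$W'_n=D_n\cup\bigcup_{i<r}\{\xi\in Z_{i,n}:\xi\le f_{\eta_i}(n)\}\cup\bigcup_{i\in I}\{\xi\in Z_{i,n}:\xi>h_i(n)\}.$$
Each individual set $W'_n$ belongs to $N$. There is $a\in\mathcal U$ such that, for all $n\in a$,
$$W_n(\vec\eta,\vec\beta)\subseteq W'_n\qquad\text{and}\qquad x\cap N\cap W'_n=\emptyset.$$
The inclusion follows from (9). For disjointness, the first two parts of $W'_n$ are handled by (8), (3) and the choice of $x$. The third is handled by the definition of $h_i$.

Let $u\subseteq a$ be finite, so that $W'=\bigcup_{n\in u}W'_n\in N$. If no extension of $\mathcal H$ omitted $W'$, then (5) and elementarity would give a countable $d\subseteq W'$, with $d\in N$, met by $\mathcal H$-almost every point. Our point $x$ would meet $d$. But $d\subseteq N\cap W'$, a contradiction. So $(a,\vec\beta)$ is admissible, and the Claim is proved.

**Step 3: playing the game.** Take a countable elementary submodel $N^*$ containing $\mathcal G,\vec\delta,K$. For $i<r$ put $\varepsilon_i=\sup(N^*\cap\delta_i)$. This ordinal has cofinality $\omega$, and equals $\delta_i$ if $i\notin I$. Choose an increasing sequence $\langle\eta_i^j:j<\omega\rangle$ of elements of $N^*\cap\delta_i$ cofinal in $\varepsilon_i$.

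We describe a strategy for I. Alongside the play, I constructs $\sigma$-filters $\mathcal H_j\in N^*$, beginning with $\mathcal H_0=\mathcal G$.

In round $j$, I chooses in $N^*$ a finite family of pairs given by the Claim for $(\mathcal H_j,\vec\eta^{\,j})$. Each such pair $(a,\vec\beta)$ satisfies $\beta_i\le\varepsilon_i$. By deleting finitely many points from $a$, I arranges that
$$f_{\beta_i}(n)\le f_{\varepsilon_i}(n)\quad\text{and}\quad f_{\eta_i^l}(n)\le f_{\eta_i^j}(n)\qquad(n\in a,\ i<r,\ l\le j).\tag{10}$$
Player I plays the resulting sets $a$. When II responds with $u_j$, I selects a pair $(a,\vec\beta)$ whose trimmed first coordinate contains $u_j$. By admissibility, Lemma 5.3(b) and elementarity, I can choose an extension $\mathcal H_{j+1}\in N^*$ of $\mathcal H_j$ that omits $\bigcup_{n\in u_j}W_n(\vec\eta^{\,j},\vec\beta)$ and decides $\kappa_j$.

Since $\mathcal F$ is suitable, some play against this strategy has $u=\bigcup_ju_j\in\mathcal F$. Fix such a play.

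**Step 4: the limit belongs to $Y$.** Every ordinal below $\mu$ is decided by some $\mathcal H_j$. By (4) and the cofinality of $K$, so is every ordinal below $\gamma$. All ordinals in $[\gamma,\lambda)$ are omitted. Hence the proper filter $\bigcup_j\mathcal H_j$ converges in $2^\lambda$ to a set $y$ with $K\subseteq y\subseteq\gamma$.

Condition (Y1) holds because it is a closed condition, and (Y3) holds because $\sup y=\gamma$. If $s$ is an $\omega$-sequence from $y\cap\kappa_n$, then $\mathcal H_{n+1}$-a.e. $x$ contains its range, and hence its code. So the code belongs to $y$, which proves (Y2).

For (Y4), let $\alpha=\|c\|_{\mathcal U}$, where $c$ is a ladder in $y$ and $\mathcal U\supseteq\mathcal F$. Note that $u\in\mathcal U$.

- If $\alpha<\gamma$, then $\alpha\in y$ by Lemma 5.1.

- Suppose $\alpha=\gamma$. Since $y\cap D_n=\emptyset$ for $n\in u$, there is a ladder $c'$ in $K$ with $c\le_{\mathcal U}c'\le f_\gamma$. Then $\|c'\|_{\mathcal U}=\gamma$, and $c'$ is a ladder in $\mathcal G$-a.e. $x$. This contradicts (6).

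- Suppose $\alpha\in(\delta_{i+1},\delta_i]$. Then $c(n)\in Z_{i,n}$ for $\mathcal U$-almost all $n$. If such an $n$ belongs to $u_j$ and $l\le j$, the omission in round $j$ and (10) give
$$f_{\eta_i^l}(n)<c(n)\le f_{\varepsilon_i}(n).$$
For every $l$, the set $\bigcup_{j\ge l}u_j$ belongs to $\mathcal U$. Hence $\eta_i^l<\alpha\le\varepsilon_i$ for all $l$, so $\alpha=\varepsilon_i$.

Thus $\Sigma(y)\setminus y\subseteq\{\varepsilon_i:i<r\}$, and $y\in Y$. Lemma 2.1(a) completes the proof. ∎

### 5.3. Removing the top point

As in Kunen's examples [12, 13], linear Lindelöfness holds because no sequence of regular uncountable length converges to the removed point.

**Lemma 5.5.** *$X$ is locally Lindelöf and linearly Lindelöf, but not Lindelöf.*

*Proof.* The sets $C_\xi=\{x\in Y:\xi\notin x\}$, for $\xi<\lambda$, are clopen in $Y$ and hence Lindelöf. Their union is $X$. By Lemma 5.2(a), every countable subset of $\lambda$ is contained in a member of $X$. So countably many $C_\xi$ never cover $X$.

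Let $A\subseteq X$ have regular uncountable size $\kappa$. By Lemma 5.2(c), we may shrink $A$ so that, for some $n$, no member of $A$ contains $\kappa_n$ as a subset.

If $\kappa>\mu$, some $C_\xi$ with $\xi<\kappa_n$ contains $\kappa$ members of $A$. If $\kappa<\mu$, increase $n$ so that $\kappa_n>\kappa$. By Lemma 5.2(b), $\bigcup A\cap\kappa_n$ is bounded in $\kappa_n$, so some $C_\xi$ contains $A$. In either case $A$ has a complete accumulation point in the Lindelöf space $C_\xi$. ∎

**Lemma 5.6.** *If closed subsets $A,B$ of $X$ both have the point $\lambda$ in their closures in $Y$, then $A\cap B\ne\emptyset$.*

*Proof.* Every countable subset of $\lambda$ is contained in a member of $A$: take a member containing the code of an enumeration of it. The sets $A_n=\{x\in A:\kappa_n\not\subseteq x\}$ increase to $A$. Hence, for some $n$, every finite subset of $\lambda$ is contained in a member of $A_n$. Otherwise the union of countably many counterexamples would be contained in no member of $A$. Fix $n$ so large that the same holds for the corresponding set $B_n$.

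Take an elementary submodel $M$ of size $\kappa_n$, closed under $\omega$-sequences, with $\kappa_n\subseteq M$ and $A,B\in M$. By Lemma 5.2(a), $z=M\cap\lambda\in X$. We show that $z\in A$; the proof for $B$ is the same.

By elementarity, every finite subset of $z$ is contained in a member of $A_n\cap M$. By compactness of $2^\lambda$, the closure of $A_n\cap M$ in $2^\lambda$ contains a set $w\supseteq z$. This set satisfies (Y1), and $w\subseteq\bigcup(A_n\cap M)$.

Let $\nu$ be $\lambda$ or some $\kappa_m$ with $m>n$. For $x\in A_n\cap M$, Lemma 5.2 gives $\sup(x\cap\nu)\in z\cap\nu$. Thus every $\xi\in w\cap\nu$ lies below some $\zeta\in z\cap\nu$. If $w$ and $z$ agree below $|\zeta|$, then (4), applied to both sets, gives $\xi\in z$.

We start with $w\cap\kappa_n=z\cap\kappa_n=\kappa_n$. Induction on $m$ therefore gives $w\cap\mu=z\cap\mu$, and the case $\nu=\lambda$ gives $w=z$. So $z$ is a point of $X$ in the closure of $A$, and hence $z\in A$. ∎

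Proposition 5.4 and Lemmas 5.6 and 2.1(b) show that $X$ is normal. With Lemma 5.5, this proves Theorem B.

## 6. Proof of the Main Theorem

Under (1), apply Theorem A. Under (2) or (3), Lemma 4.1 gives a suitable filter. Let $\mu=\mathfrak c^{+\omega}$. If $\mu^{\aleph_0}=\mu^+$, apply Theorem B. Otherwise Fact 2.3 gives a good scale, and Theorem A applies. ∎

The proof shows that the existence of a suitable filter is enough on its own. I do not know whether ZFC proves that there is one.

## References

1. U. Abraham and M. Magidor, *Cardinal arithmetic*, in Handbook of Set Theory, Springer, 2010.
2. A. V. Arhangel'skii and R. Z. Buzyakova, *Convergence in compacta and linear Lindelöfness*, Comment. Math. Univ. Carolin. 39 (1998), 159–166.
3. J. Cummings, *Squares, scales and lines*, arXiv:2509.16755.
4. J. Cummings, M. Foreman and M. Magidor, *Squares, scales and stationary reflection*, J. Math. Log. 1 (2001).
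5. J. Cummings and M. Magidor, *Martin's Maximum and weak square*, Proc. Amer. Math. Soc. 139 (2011).
6. N. R. Howes, *Ordered coverings and their relationship to some unsolved problems in topology*, Proc. Washington State Univ. Conf. on General Topology, 1970.
7. T. Jech, *Set Theory*, third edition, Springer, 2003.
8. I. Juhász, V. V. Tkachuk and R. G. Wilson, *Weakly linearly Lindelöf monotonically normal spaces are Lindelöf*, arXiv:1610.04506.
9. J. Ketonen, *On the existence of P-points in the Stone–Čech compactification of integers*, Fund. Math. 92 (1976).
10. M. Kojman and V. Lubitch, *Sequentially linearly Lindelöf spaces*, Topology Appl. 128 (2003).
11. M. Kojman and S. Shelah, *A ZFC Dowker space in $\aleph_{\omega+1}$: an application of pcf theory to topology*, Proc. Amer. Math. Soc. 126 (1998).
12. K. Kunen, *Locally compact linearly Lindelöf spaces*, Comment. Math. Univ. Carolin. 43 (2002), 155–158.
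13. K. Kunen, *Small locally compact linearly Lindelöf spaces*, Topology Proc. 29 (2005).
14. A. S. Miščenko, *Finally compact spaces*, Soviet Math. Dokl. 3 (1962).
15. O. Pavlov, *A first countable linearly Lindelöf not Lindelöf space*, Topology Appl. 158 (2011).
16. A. Rinot and R. Shalev, *A guessing principle from a Souslin tree, with applications to topology*, arXiv:2104.09150.
17. M. E. Rudin, *A normal space $X$ for which $X\times I$ is not normal*, Fund. Math. 73 (1971).
18. M. E. Rudin, *Some conjectures*, in Open Problems in Topology, North-Holland, 1990.
19. S. Shelah, *Cardinal Arithmetic*, Oxford University Press, 1994.
20. J. R. Steel, *PFA implies $\mathsf{AD}^{L(\mathbb R)}$*, J. Symbolic Logic 70 (2005).
21. S. Todorčević, *Partition Problems in Topology*, Contemp. Math. 84, Amer. Math. Soc., 1989.
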